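\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dimH}{dim_H}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Hor}{\mathbb{V}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Gh}{G_h(n,m)}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Higher transversality of isotropic projections]
{Higher transversality of isotropic projections, sharp exceptional sets
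and Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the transversality of isotropic projections in $\R^{2n}$ from single
directions to fractal families of fibres, with the optimal exponent. As a
consequence we determine, for all values of the parameters, the largest possible
dimension of the set of isotropic $m$-planes on which a set of dimension $a$ has
a projection of dimension less than $s$. The argument also settles this question
for the full Grassmannian, which proves a conjecture of Cholak, Cs\"ornyei, Lutz,
Lutz, Mayordomo and Stull. Sharp estimates for horizontal projections in the
Heisenberg groups follow.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For integers $0<m\leq n$, let $\Gh$ be the manifold of those $m$-dimensional
subspaces of $\R^{2n}$ on which the standard symplectic form vanishes, and let
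$\mu_{n,m}$ be its invariant probability measure. The orthogonal projections
$P_V$ onto these isotropic planes govern the horizontal projections of the
Heisenberg group $\He^n$. Hovila \cite[Theorem 1.1]{H} proved that they form a
transversal family. Transversality concerns one direction at a time. In terms of
measure, it gives
\begin{equation}\label{trans}
 \mu_{n,m}\{V : |P_Vz|\leq\delta|z|\}\leq C\delta^m \quad\text{for } z\neq0.
\end{equation}
A projection which lowers the dimension of a set by a large amount has to contract
many directions at once, and this should be much rarer. We say that $P_V$
\emph{$(s,v)$-collapses} a measure at scale $\delta$ if a substantial part of the
measure lies on an at most $s$-dimensional family of $\delta$-fibres of $P_V$ and
is at least $v$-dimensional on each of them; see Definition \ref{collapse}. Write
$t_+=\max\{t,0\}$ and, for positive integers $p$ and $q$,
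\begin{equation}\label{defN}
 N(p,q)=pq-\binom h2,\quad\text{where } h=\min\{p,(q-n+m)_+\}.
\end{equation}
We prove the following higher transversality estimate.

\begin{theorem}\label{main}
Let $0\leq s<m\leq n$ and $0<v\leq 2n-m$, and write
\begin{equation}\label{parts}
 s=m-p+\sigma,\quad v=q-1+\beta,\qquad p,q\in\Z,\quad 0\leq\sigma<1,\quad
 0<\beta\leq1.
\end{equation}
For each $\eps>0$ there is $\eta>0$ such that the following holds for all small
$\delta>0$. For every probability measure $\mu$ on $[0,1]^{2n}$, the set $\cE$ of
planes $V\in\Gh$ for which $P_V$ $(s,v)$-collapses $\mu$ at scale $\delta$ with
constant $\delta^{-\eta}$ satisfies
\[
 \mu_{n,m}(\cE)\leq\delta^{N(p,q)-(\sigma-\beta)_+-\eps}.
\]
The same holds for the full Grassmannian $G(d,m)$, $0<m<d$, with $d$ in place of
$2n$ and $pq$ in place of $N(p,q)$. In both cases the exponent is optimal.
\end{theorem}

For $s=0$, $v=1$ and the length measure on a segment, this is \eqref{trans} up to
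the factor $\delta^{-\eps}$. The full range of $s$ and $v$ solves the exceptional
set problem. Below, $\dim$ is Hausdorff dimension and $\{t\}=t-\lfloor t\rfloor$.

\begin{theorem}\label{exceptional}
Let $\max\{0,a-d+m\}<s\leq\min\{a,m\}$, and put
\[
 p=\lfloor m-s\rfloor+1,\quad q=\lfloor a-s\rfloor+1,\quad
 \chi=\bigl(1-\{m-s\}-\{a-s\}\bigr)_+.
\]
Taking suprema over all analytic (or all compact) sets $E\subset\R^d$ with
$\dim E=a$, we have the following.
\begin{itemize}
\item[(1)] If $d=2n$ and $0<m\leq n$, then
\[
 \sup_E\dim\{V\in\Gh:\dim P_V(E)<s\}=2nm-\frac{m(3m-1)}2-N(p,q)+\chi.
\]
\item[(2)] If $0<m<d$, then
\[
 \sup_E\dim\{V\in G(d,m):\dim P_V(E)<s\}=m(d-m)-pq+\chi.
\]
\end{itemize}
\end{theorem}

Transversality and the theory of Peres and Schlag \cite{PS} show that the
exceptional set in (1) has codimension at least $\max\{m-s,a-s\}$, see
\cite[Theorem 4.2]{H}. Theorem \ref{exceptional} replaces this maximum by a
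quantity which grows like the product. For example, when $m=n=a$ and $s=1$, the
bound $\binom n2+1$ for the dimension drops to $1$. Part (2) is
\cite[Conjecture 1.5]{CCLLMS}. It was proved for $d=2$ by Ren and Wang \cite{RW},
and for $m=1$ and $m=d-1$ in \cite{CCLLMS}.

Section \ref{preli} fixes the notation and recalls the planar theorem of Ren and
Wang, which is the only deep result that we use. Section \ref{trans_sect} contains
the proof of the estimates in Theorem \ref{main}. In Section \ref{appl} we deduce
Theorem \ref{exceptional}, give the examples which show that both theorems are
sharp, discuss related work and pass to the Heisenberg groups.

\section{Preliminaries}\label{preli}

We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of the scale. The total
mass of a measure $\phi$ is $\|\phi\|$. The Grassmannian $G(d,m)$ carries the
metric $\|P_V-P_W\|$ and the invariant probability measure $\gamma_{d,m}$. For
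non-measurable sets of planes we use outer measure. If $e$ is uniformly distributed
on $S^{k-1}$ and $\Sigma\subset\R^k$ is a convex set containing $0$, then polar
coordinates give
\begin{equation}\label{sphere}
 \Prob(e\in\Sigma)\lesssim\vol(\Sigma\cap B(0,1)).
\end{equation}

\subsection{Symplectic geometry}

The standard form on $\R^{2n}$ is
\[
 \omega(z,z')=\sum_{i=1}^n (z_{n+i}z'_i-z_iz'_{n+i})=(Jz\,|\,z'),
\]
where $J$ is orthogonal and $J^2=-I$. Thus $V$ is isotropic exactly when
$V\perp JV$. The unitary group $U(n)$ acts transitively on $S^{2n-1}$ and on
$\Gh$, the measure $\mu_{n,m}$ is the image of its Haar measure, and
$\dim\Gh=2nm-m(3m-1)/2$; see \cite[Section 2]{BFMT}.

Write the points of $\R^d$ as $(y,x)\in\R^m\times\R^{d-m}$. To an
$m\times(d-m)$ matrix $M$ we attach the plane and the linear map
\[
 V_M=\{(\xi,M^T\xi):\xi\in\R^m\},\qquad \pi_M(y,x)=y+Mx.
\]
Then $M\mapsto V_M$ is a chart of $G(d,m)$. We have $\pi_M=\pi_M\circ P_{V_M}$,
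and $\pi_M$ is bi-Lipschitz on $V_M$, uniformly for bounded $M$.

In the symplectic case we order the coordinates as
\[
 y=(z_1,\dots,z_m),\qquad x=(z_{n+1},\dots,z_{2n},z_{m+1},\dots,z_n),
\]
and split $M=(A_1\ A_2\ A_3)$ into blocks with $m$, $n-m$ and $n-m$ columns.
Evaluating $\omega$ on the rows of $(I\ M)$, we find that
\begin{equation}\label{isotropic}
 V_M\in\Gh\quad\Longleftrightarrow\quad S=A_1+A_2A_3^T\text{ is symmetric}.
\end{equation}
So $A_2$, $A_3$ and the symmetric matrix $S$ are free coordinates on $\Gh$.

\subsection{Heisenberg groups}

The group $\He^n$ is $\R^{2n}\times\R$ with the product
$(z,t)*(z',t')=(z+z',t+t'+2\omega(z,z'))$. We denote by $\dimH$ the Hausdorff
dimension in the left invariant metric given by the gauge $(|z|^4+t^2)^{1/4}$.
Each $V\in\Gh$ determines a horizontal subgroup $\Hor=V\times\{0\}$, on which this
metric is Euclidean, and a horizontal projection $P_\Hor(z,t)=(P_Vz,0)$. With
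$\Pi(z,t)=z$, one has
\begin{equation}\label{drop}
 \dim\Pi(E)\geq\dimH E-2\quad\text{for } E\subset\He^n,
\end{equation}
see \cite[Proof of Theorem 1.1]{BFMT}.

\subsection{Projections in the plane}

Put $f_\theta(x,y)=y-\theta x$, and let $r$ be a dyadic number. A \emph{dyadic
$r$-tube} is the union of the lines $\{f_\theta=b\}$, where $(\theta,b)$ ranges
over a dyadic $r$-square in $[-1,1]\times\R$. A non-empty finite family
$\mathcal P$ of dyadic $r$-squares is an \emph{$(r,t,C)$-set} if every ball of
radius $\rho\geq r$ meets at most $C\rho^t\#\mathcal P$ of them. The same term is
applied to tubes through the squares that define them. The next result is
\cite[Theorem 4.1]{RW}.

\begin{theorem}[Ren and Wang]\label{renwang}
Let $0<t\leq2$, $0<\tau\leq1$ and $\eps>0$. There is $\eta>0$ such that the
following holds for small $r$. Let $\mathcal P$ be an $(r,t,r^{-\eta})$-set of
squares in $[0,1)^2$. For each $Q\in\mathcal P$, let $\mathcal T(Q)$ be an
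$(r,\tau,r^{-\eta})$-set of exactly $k$ tubes meeting $Q$. Then
\[
 \#\bigcup_{Q\in\mathcal P}\mathcal T(Q)\geq k\,r^{-\min\{t,(t+\tau)/2,1\}+\eps}.
\]
\end{theorem}

We shall use it in the following standard form.

\begin{corollary}\label{rwmeasure}
Let $0<t\leq2$, $0<\tau\leq1$ and $0\leq u<\min\{t,(t+\tau)/2,1\}$. There is
$\eta>0$ such that the following holds for small dyadic $r$. Let $\mu$ and $\nu$
be measures of mass at most $1$ on $[0,1)^2$ and $[0,1)$, which give each ball of
radius $\rho\geq r$ mass at most $r^{-\eta}\rho^t$ and $r^{-\eta}\rho^\tau$,
respectively. Then the set
\[
 H_r=\bigl\{(z,\theta):\mu\{z':|f_\theta(z'-z)|\leq r\}\geq r^u\bigr\}
\]
satisfies $(\mu\times\nu)(H_r)\leq r^\eta$.
\end{corollary}

\begin{proof}
Suppose not. By dyadic pigeonholing there are $w_1,w_2>0$ such that $H_r$ meets at
least $r^{2\eta}/(w_1w_2)$ products $Q\times I$ of a dyadic $r$-square with
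$\mu(Q)\in[w_1,2w_1)$ and a dyadic $r$-interval with $\nu(I)\in[w_2,2w_2)$. There
are at most $1/w_1$ such squares and $1/w_2$ such intervals. Hence there is a
family $\mathcal P$ of at least $r^{2\eta}/(2w_1)$ squares, each of which occurs
with at least $k=\lceil r^{2\eta}/(2w_2)\rceil$ intervals. For each
$Q\in\mathcal P$ keep $k$ of these intervals $I$, choose
$(z,\theta)\in H_r\cap(Q\times I)$, and put in $\mathcal T(Q)$ the tube whose
square contains $(\theta,f_\theta(z))$.

Then $\mathcal P$ is an $(r,t,r^{-4\eta})$-set and each $\mathcal T(Q)$ is an
$(r,\tau,r^{-4\eta})$-set. The $r$-neighbourhood of each chosen tube has
$\mu$-measure at least $r^u$, and for fixed $I$ these neighbourhoods have bounded
overlap in the unit square. So there are
$\lesssim r^{-u}/w_2\lesssim kr^{-u-2\eta}$ tubes in all. For small $\eta$ this
contradicts Theorem \ref{renwang}.
\end{proof}

\section{Higher transversality}\label{trans_sect}

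We first make precise the notion used in Theorem \ref{main}.

\begin{definition}\label{collapse}
A linear map $\pi$ on $\R^d$ \emph{$(s,v)$-collapses} a Borel probability measure
$\mu$ \emph{at scale $\delta$ with constant $K$} if there is a finite family $\cF$
of non-zero measures, called \emph{fibres}, with the following properties.
\begin{itemize}
\item[(1)] $\sum_{\phi\in\cF}\phi\leq\mu$ and $\sum_{\phi\in\cF}\|\phi\|\geq1/K$.
\item[(2)] $\diam\pi(\spt\phi)\leq K\delta$ for all $\phi\in\cF$.
\item[(3)] Each ball of radius $r\geq\delta$ meets $\pi(\spt\phi)$ for at most
 $K(r/\delta)^s$ fibres $\phi$.
\item[(4)] $\phi(B(z,r))\leq Kr^v\|\phi\|$ for all $\phi\in\cF$, $z\in\R^d$ and
 $r\geq\delta$.
\end{itemize}
\end{definition}

In this section $\delta$ runs through a sequence of dyadic numbers tending to $0$.
Measures and sets may depend on $\delta$, but dimensions and exponents do not, and
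all measures live in a fixed ball. We write $X\lessapprox Y$ if
$X\leq\delta^{-o(1)}Y$, uniformly in the planes, fibres, points and radii
involved. The word ``collapses'' refers to the scale $\delta$ and to a constant
$K\lessapprox1$ common to all the maps in question. It suffices to prove the
bounds of Theorem \ref{main} in this setting, with $\lessapprox$ in place of the
factor $\delta^{-\eps}$. Indeed, if they failed for some $\eps$, there would be a
sequence of counterexamples with $\delta,\eta\to0$.

Three simple observations will be used repeatedly.

\emph{Stability.} If $P_V$ collapses $\mu$ and $\|P_V-P_W\|\leq\delta$, then $P_W$
collapses $\mu$ with the same fibres and a constant $\lesssim K$. On a manifold of
planes of dimension $D$, a bound $\delta^c$ in Theorem \ref{main} is therefore
equivalent to the bound $\delta^{c-D}$ for the cardinality of $\delta$-separated
subsets of $\cE$.

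\emph{Refinement.} Suppose that $\phi'\leq\phi$ for $\phi\in\cF$ and that
$\lambda=\sum\|\phi'\|\gtrapprox1$. The measures $\phi'$ with
$\|\phi'\|\geq\lambda\|\phi\|/2$ have total mass at least $\lambda/2$, so they
again form a family of fibres.

\emph{Averaging.} Let $\mu_\theta\leq\mu$, $\theta\in\Theta$, be finitely many
measures of mass at least $\lambda$. Every finite Borel partition has a cell $R$
with $\sum_\theta\mu_\theta(R)\geq\lambda\mu(R)\#\Theta>0$. For this cell,
$\mu_\theta(R)\geq\lambda\mu(R)/2$ for at least $\lambda\#\Theta/2$ indices
$\theta$.

Theorem \ref{main} rests on the next two propositions. In both, $p,q,\sigma,\beta$
are as in \eqref{parts}, and $\cE$ is a set of $m$-planes whose projections
$(s,v)$-collapse $\mu$.

\begin{proposition}\label{block}
If $\cE\subset G(d,m)$, then
$\gamma_{d,m}(\cE)\lessapprox\delta^{pq-(\sigma-\beta)_+}$. If $\cE\subset\Gh$,
then $\mu_{n,m}(\cE)\lessapprox\delta^{pq-\binom p2-(\sigma-\beta)_+}$.
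\end{proposition}

\begin{proposition}\label{step}
Let $\cE\subset\Gh$, $p\geq2$ and $\ell=\min\{q,n-m+1\}$. There is a set
$\cE'\subset G_h(n,m-1)$ of planes whose projections $(s,v)$-collapse $\mu$, such
that $\mu_{n,m}(\cE)\lessapprox\delta^\ell\mu_{n,m-1}(\cE')$.
\end{proposition}

Let us check that they imply the estimates in Theorem \ref{main}. Proposition
\ref{block} covers the full Grassmannian, and also the isotropic case when $p=1$ or
$h=p$. Otherwise $p\geq2$ and $h=(q-n+m)_+<p$, and we use induction on $p$.
Replacing $m$ by $m-1$ leaves $q,\sigma,\beta$ unchanged and replaces $(p,h)$ by
$(p-1,(h-1)_+)$. This lowers \eqref{defN} by exactly $q-(h-1)_+=\ell$, so
Proposition \ref{step} completes the induction.

We turn to Proposition \ref{block}, beginning with the planar case. Several
variants of Theorem \ref{renwang} with conditions like (3) are known, see
\cite{DW,OS,WW}, and the next lemma is of this kind. Its proof combines a
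rescaling familiar from that work with a bootstrapping argument in the spirit of
\cite{OSW}. What matters for us is that no non-concentration is required of
$\Theta$, so that the lemma applies to arbitrary slices of a set of matrices.

\begin{lemma}\label{planar}
Let $0\leq\sigma<1$ and $0<\beta\leq1$. Let $\Theta\subset[-1,1]$ be
$\delta$-separated, and suppose that each $f_\theta$, $\theta\in\Theta$,
$(\sigma,\beta)$-collapses a probability measure $\mu$ on $\R^2$. Then
$\#\Theta\lessapprox\delta^{-(\sigma-\beta)_+}$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $\#\Theta\geq\delta^{-\tau-\eps}$ for some
$\eps>0$ and $(\sigma-\beta)_+<\tau<1$. Among the dyadic intervals of length in
$[\delta,1]$, let $I=[\theta_0,\theta_0+\rho)$ maximize
$\#(\Theta\cap I)/|I|^\tau$. The maximum is $\gtrsim\delta^{-\tau-\eps}$, whereas
$\#(\Theta\cap I)\leq\rho/\delta$. Hence $\Delta=\delta/\rho\lesssim\delta^\eps$,
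and $\lessapprox$ has the same meaning for the scales $\delta$ and $\Delta$.

Partition the plane into the parallelograms
\[
 R=\{(x,y):j\leq x<j+1,\ k\rho\leq f_{\theta_0}(x,y)<(k+1)\rho\},\quad j,k\in\Z.
\]
For $\theta\in\Theta\cap I$, each fibre of $f_\theta$ meets $\lessapprox1$ of
them, and we replace it by its heaviest piece. By averaging, there is one $R$ such
that the fibres in $R$ have total mass $\gtrapprox\mu(R)>0$ for a proportion
$\gtrapprox1$ of $\Theta\cap I$. Keep these directions, normalize $\mu|_R$, and
change variables by
\[
 x'=x-j,\qquad y'=f_{\theta_0}(x,y)/\rho-k,\qquad\theta'=(\theta-\theta_0)/\rho.
\]
For fixed $\theta$, the function $f_{\theta'}(x',y')$ differs from
$f_\theta(x,y)/\rho$ by a constant. So conditions (1)--(3) hold at scale $\Delta$.
Condition (4) holds as well: an original fibre lies within $K\delta$ of a line of
bounded slope, and hence $\phi\{|x-b|\leq r\}\lessapprox r^\beta\|\phi\|$ for all
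$b$ and all $r\geq\delta$. After renaming $\Delta$ as $\delta$, we may thus assume
that $\mu$ lives on $[0,1)^2$, that $\Theta\subset[0,1)$ and, by the maximality of
$I$, that
\begin{equation}\label{thetafrostman}
 \#(\Theta\cap B(\theta,r))\lessapprox r^\tau\#\Theta\quad\text{for } r\geq\delta.
\end{equation}

Call $u\geq0$ \emph{attainable} if, for all $\theta$ in a set
$\Theta'\subset\Theta$ with $\#\Theta'\gtrapprox\#\Theta$, the fibres of
$f_\theta$ can be chosen so that their sum $\mu_\theta$ satisfies
\begin{equation}\label{attain}
 \mu_\theta\{|f_\theta-b|\leq r\}\lessapprox r^u
 \quad\text{for } b\in\R,\ r\geq\delta.
\end{equation}
Clearly $0$ is attainable. Every attainable $u$ is at most $\sigma$, since there
are $\lessapprox\delta^{-\sigma}$ fibres, each of mass $\lessapprox\delta^u$. We
claim that if $u$ is attainable, then so is every non-negative
\[
 u'<\min\{u+\beta,\ (u+\beta+\tau)/2,\ 1\}.
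\]
For $u\leq\sigma$, this minimum exceeds $u$ by at least
$\min\{\beta,(\beta+\tau-\sigma)/2,1-\sigma\}>0$. So finitely many applications of
the claim give a contradiction.

To prove the claim, put $t=u+\beta$. By (2) and \eqref{attain}, the fibres which
meet a ball $B$ of radius $r\geq\delta$ have total mass $\lessapprox r^u$. Thus
$\mu_\theta(B)\lessapprox r^t$ by (4). Let $\nu$ be the uniform probability
measure on $\Theta'$, and set
\[
 \lambda=\min_{\theta\in\Theta'}\|\mu_\theta\|,\qquad
 \bar\mu=\int\mu_\theta\,d\nu(\theta),\qquad X=\{d\bar\mu/d\mu\geq\lambda/2\}.
\]
Then $\bar\mu(X)\geq\lambda/2$ and
$\mu(X\cap B)\leq2\bar\mu(B)/\lambda\lessapprox r^t$. Let $\eta$ be given by
Corollary \ref{rwmeasure} for $t,\tau,u'$. In view of \eqref{thetafrostman}, we
can choose $r_0\gtrapprox1$ so small that the corollary applies to $\mu|_X$ and
$\nu$ at every dyadic $r\in[\delta,r_0]$, and that the sum of $r^\eta$ over these
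$r$ is at most $\lambda/4$. Restrict $\mu_\theta$ to the points $z\in X$ for which
$(z,\theta)$ lies in none of the corresponding sets $H_r$. The restrictions have
average mass at least $\lambda/4$. They satisfy \eqref{attain} with exponent $u'$,
by the definition of $H_r$ for $r\leq r_0$ and trivially for $r>r_0$. Keeping the
$\theta$ for which the mass is at least $\lambda/8$ and refining their fibres, we
see that $u'$ is attainable.
\end{proof}

We shall apply this lemma to each entry in the upper left $p\times q$ block of $M$.
For this the coordinates must be in general position, which is arranged by the
averaging argument of Kaufman \cite{K}. Put $\sigma_p=\sigma$, $\beta_q=\beta$,
$\sigma_i=0$ for $i<p$ and $\beta_j=1$ for $j<q$. Thus
\begin{equation}\label{exponents}
 s\leq m-i+\sigma_i\quad\text{and}\quad v\geq j-1+\beta_j
 \qquad\text{for } i\leq p,\ j\leq q.
\end{equation}

\begin{lemma}\label{generic}
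Let $\cV\subset\cE$ be finite. After applying one rotation to $\mu$ and $\cV$,
unitary in the isotropic case, and passing to a fixed proportion of $\cV$, the
following holds. Each $V\in\cV$ equals $V_M$ with $\|M\|\leq1$, and $\pi_M$
$(s,v)$-collapses $\mu$ with fibres such that, for all $\delta\leq r\leq1$ and
all $b$:
\begin{itemize}
\item[(a)] For $i\leq p$, the set
 $\{w\in\R^m:|w_i-b_i|\leq r,\ |w_l-b_l|\leq\delta\text{ for }l>i\}$ meets
 $\pi_M(\spt\phi)$ for $\lessapprox(r/\delta)^{\sigma_i}$ fibres $\phi$.
\item[(b)] For $j\leq q$ and every fibre $\phi$,
\[
 \phi\{(y,x):|x_j-b_j|\leq r,\ |x_l-b_l|\leq\delta\text{ for }l<j\}
 \lessapprox\delta^{j-1}r^{\beta_j}\|\phi\|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be Haar distributed in $O(d)$, or in $U(n)$. Fix $V\in\cV$ and a point
$z_\phi\in\spt\phi$ for each of its fibres. We condition on the event that
$gV=V_M$ with $\|M\|\leq1$, whose probability is a positive constant.

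For every $z$, the vector $\pi_M(gz)$ has length comparable to $|P_Vz|$, and its
distribution is invariant under $O(m)$. To see the latter, let $O\in O(m)$ act on
$y$, and in the isotropic case also on $(x_1,\dots,x_m)$, so that the action is
unitary. Composing $g$ with this map preserves Haar measure and $\|M\|$, and
replaces $\pi_M(gz)$ by $O\pi_M(gz)$.

Consider the set in (a) centred at $\pi_M(gz_\phi)$, with $r$ and $\delta$
doubled. Group the fibres $\phi'$ according to the dyadic size $\rho$ of
$\max\{\delta,|P_V(z_{\phi'}-z_\phi)|\}$. By (3), \eqref{sphere} and
\eqref{exponents}, the expected number of points $\pi_M(gz_{\phi'})$ in the set is
\[
 \lessapprox\sum_\rho(\rho/\delta)^{m-i+\sigma_i}(\delta/\rho)^{m-i}
 \min\{1,r/\rho\}\lessapprox(r/\delta)^{\sigma_i}.
\]
Next fix $z\in\spt\phi$, and consider the doubled set in (b) centred at $gz$.
Before the conditioning, $g(z'-z)$ is uniformly distributed on a sphere, for both
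groups. So by (4), the expected mass of this set for the rotated fibre is
\[
 \lessapprox\sum_\rho\rho^{j-1+\beta_j}\|\phi\|(\delta/\rho)^{j-1}\min\{1,r/\rho\}
 \lessapprox\delta^{j-1}r^{\beta_j}\|\phi\|.
\]
Call $(\phi,z)$ regular if all these random quantities, for all $i$, $j$ and all
dyadic $r$, are at most $\log^2(1/\delta)$ times the above bounds. By Markov's
inequality, each pair is regular with probability at least $1/2$.

By Fubini's theorem, there is $g$ such that for a fixed proportion of $\cV$ we have
$\|M\|\leq1$ and the regular pairs carry a fixed proportion of $\sum\|\phi\|$.
Restrict the fibres to the regular pairs and refine. A set as in (a) or (b) lies in
the doubled set centred at any of its points. This gives (b), and it gives (a) for
the points $z_\phi$ of the remaining fibres. By (2), the bound (a) for their
supports follows.
\end{proof}

\begin{lemma}\label{entry}
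Let $i\leq p$ and $j\leq q$. Consider a set of matrices as in Lemma \ref{generic}
whose entries $M_{ij}$ are $\delta$-separated, and which agree up to $O(\delta)$
in all positions $(k,l)\neq(i,j)$ with $k\geq i$ and $l\geq j$. This set has
$\lessapprox\delta^{-(\sigma_i-\beta_j)_+}$ elements.
\end{lemma}

\begin{proof}
Fix one of the matrices, $M^0$, and define linear functions on $\R^d$ by
\[
 \psi_i=y_i+\sum_{l>j}M^0_{il}x_l,\qquad
 \psi_k=y_k+\sum_{l\geq j}M^0_{kl}x_l\quad\text{for } k>i.
\]
For any $M$ in the set, the coordinates of $w=\pi_M(y,x)$ satisfy, on $\spt\mu$,
\begin{equation}\label{rows}
\begin{aligned}
 w_i&=\psi_i+M_{ij}x_j+\sum_{l<j}M_{il}x_l+O(\delta),\\
 w_k&=\psi_k+\sum_{l<j}M_{kl}x_l+O(\delta)\quad\text{for } k>i.
\end{aligned}
\end{equation}
Partition $\R^d$ into the preimages $R$ of the dyadic $\delta$-cubes under the map
\[
 (x_1,\dots,x_{j-1},\psi_{i+1},\dots,\psi_m).
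\]
This partition does not depend on $M$. By (2) and \eqref{rows}, a fibre $\phi$ of
$\pi_M$ meets $\lessapprox\delta^{-(j-1)}$ cells. Hence at least half of its mass
is carried by pieces $\phi|_R$ with $\phi(R)\gtrapprox\delta^{j-1}\|\phi\|$, and
we keep only these. By (b), they satisfy
\begin{equation}\label{piece}
 \phi(R\cap\{|x_j-b|\leq r\})\lessapprox r^{\beta_j}\phi(R)
 \quad\text{for } b\in\R,\ r\geq\delta.
\end{equation}
By averaging, there is one cell $R$ in which the pieces have total mass
$\gtrapprox\mu(R)>0$ for a proportion $\gtrapprox1$ of the matrices.

Let $\mu'$ be the image of $\mu|_R/\mu(R)$ under $(x_j,\psi_i):\R^d\to\R^2$. For
each remaining $M$ put $\theta=-M_{ij}$. By \eqref{rows}, the functions
$w_i-f_\theta(x_j,\psi_i)$ and $w_k$, $k>i$, are constant on $R$ up to
$O(\delta)$. Therefore $f_\theta$ $(\sigma_i,\beta_j)$-collapses $\mu'$, with the
images of the measures $\phi|_R/\mu(R)$ as fibres. Indeed, (1) holds by the choice
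of $R$, (2) is inherited, (3) follows from (a), and (4) follows from
\eqref{piece}. Now apply Lemma \ref{planar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Let $\cV$ be a maximal $\delta$-separated subset of $\cE$, and apply Lemma
\ref{generic}. We count the resulting matrices by specifying, one entry at a time,
the dyadic $\delta$-interval which contains the entry. We go through the columns
from right to left, and through each column from bottom to top. Then all positions
$(k,l)\neq(i,j)$ with $k\geq i$ and $l\geq j$ precede $(i,j)$.

Each entry has $\lesssim\delta^{-1}$ possible intervals. If $i\leq p$ and
$j\leq q$, Lemma \ref{entry}, applied to the worst choice of the preceding
intervals, leaves only $\lessapprox\delta^{-(\sigma_i-\beta_j)_+}$ of them. This
exponent is zero unless $(i,j)=(p,q)$. Therefore
\[
 \#\cV\lessapprox\delta^{-m(d-m)+pq-(\sigma-\beta)_+},
\]
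which gives the first claim.

In the isotropic case, \eqref{isotropic} expresses each entry $M_{ij}$ with
$j<i\leq m$ as a polynomial in $M_{ji}$, $A_2$ and $A_3$, all of which precede it.
Such an entry has $\lesssim1$ possible intervals. There are $\dim\Gh$ other
entries, and at least $pq-\binom p2$ of them lie in the $p\times q$ block. This
gives the second claim.
\end{proof}

It remains to prove Proposition \ref{step}. The idea is that a typical hyperplane
$U\subset V$ already determines the fibres of $P_V$, and that the remaining
direction of $V$ is almost orthogonal to them. This restriction is weak when the
fibres are nearly parallel to $JU$, since $V$ is orthogonal to $JU$ anyway. In
that case, however, the fibres also locate $JV$, and we show that the gain makes
up for the loss.

\begin{proof}[Proof of Proposition \ref{step}]
By stability, we may assume that $\cE$ is a finite union of Borel sets, on each of
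which the family of fibres is constant. For $U\in G_h(n,m-1)$ put
$Y=(U+JU)^\perp$. This space is invariant under $J$ and has dimension
$2(n-m+1)\geq2\ell$. The isotropic $m$-planes containing $U$ are the planes
$V=U+\R e$ with $e$ a unit vector in $Y$. We give the pairs $(U,e)$ their
$U(n)$-invariant probability measure. Then $U$ and $V$ have the laws $\mu_{n,m-1}$
and $\mu_{n,m}$. Given $U$, the vector $e$ is uniform on the unit sphere of $Y$.
Given $V$, it is uniform on the unit sphere of $V$.

\emph{Step 1: a small set of directions.} For
$\mathbf z=(z_0,\dots,z_\ell)\in(\spt\mu)^{\ell+1}$, let
$Z:\R^\ell\to\R^{2n}$ be the matrix with columns $z_l-z_0$. Let
$\lambda_1\geq\dots\geq\lambda_\ell\geq0$ be the singular values of $T=P_YZ$. With
a number $L\lessapprox1$ to be fixed in Step 2, let $\Sigma(U,\mathbf z)$ be the
convex set of all $e\in Y$ with $|e|\leq1$ and
\begin{equation}\label{sigma}
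 |T^*e|\leq L\delta,\qquad\dist\bigl(Je,T(B(0,L))\bigr)\leq L(\lambda_\ell+\delta).
\end{equation}
We claim that
\begin{equation}\label{volume}
 \vol\Sigma(U,\mathbf z)\lessapprox\delta^\ell.
\end{equation}
By the first condition, the coordinate of $e$ along the $l$th left singular vector
of $T$ is $\lessapprox\delta/(\lambda_l+\delta)$ in absolute value. By the second,
$e$ lies in a box whose sides are $\lesssim L$ times
\[
 \lambda_1+\delta,\ \dots,\ \lambda_\ell+\delta,\ \lambda_\ell+\delta,\ \dots,\
 \lambda_\ell+\delta.
\]
The volume of a $k$-dimensional section of a box is at most a constant times the
product of its $k$ longest sides. As $\dim Y-\ell\geq\ell$, the sections of
codimension $\ell$ have volume $\lessapprox\prod_{l\leq\ell}(\lambda_l+\delta)$.
Integrating over the $\ell$ coordinates above gives \eqref{volume}.

\emph{Step 2: a typical direction of $V$ lies in this set.} Fix $V\in\cE$ and one
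of its fibres $\phi$. Choose $z_0,\dots,z_\ell$ independently with law
$\phi/\|\phi\|$. Independently of them, choose a uniform unit vector $e\in V$, and
let $U=V\cap e^\perp$. We show that, for a suitable $L\lessapprox1$,
\begin{equation}\label{typical}
 \Prob\bigl(e\in\Sigma(U,\mathbf z)\bigr)\geq0.98.
\end{equation}
By (2), $\|P_VZ\|\lessapprox\delta$, which gives the first condition in
\eqref{sigma}. By (4), the $r$-neighbourhood of an affine $(\ell-1)$-plane has
$\phi$-measure $\lessapprox r^{v-\ell+1}\|\phi\|$ for $r\geq\delta$, and
$v>\ell-1$. So with probability at least $0.99$, each $z_l$ is at distance
$\gtrapprox1$ from the affine hull of its predecessors. Then
$|Z\xi|\geq\kappa|\xi|$ for all $\xi$, where $\kappa\gtrapprox1$. Fix such a
$\mathbf z$.

With $W=(V+JV)^\perp$ we have the orthogonal decompositions
\[
 \R^{2n}=V\oplus JV\oplus W,\qquad Y=\R e\oplus\R Je\oplus W.
\]
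Let the unit vector $\xi$ minimize $|P_WZ\xi|$, and call the minimum $\alpha$. Both
are independent of $e$, and $\alpha\leq\lambda_\ell$. If $\alpha\geq\kappa/2$, the
second condition in \eqref{sigma} holds as soon as $L\geq2/\kappa$. Otherwise
$|P_{JV}Z\xi|\geq\kappa/4$. As $Je$ is uniform on the unit sphere of $JV$, the
number $t=(Z\xi\,|\,Je)$ then satisfies $|t|\gtrsim\kappa$ with probability at
least $0.99$. Moreover,
\[
 |T\xi-tJe|\leq\alpha+\|P_VZ\|\lessapprox\lambda_\ell+\delta.
\]
Dividing by $t$ gives the second condition, and \eqref{typical} follows.

\emph{Step 3: good pairs.} Keep $V$ fixed, and choose a point
$z_\phi\in\spt\phi$ for each fibre. Since $p\geq2$, we have $s<m-1$. For
$r\geq\delta$, the expected number of fibres $\phi'$ with
$|P_U(z_{\phi'}-z_\phi)|\leq r$ is therefore
\[
 \lessapprox\sum_{\rho\geq r\text{ dyadic}}(\rho/\delta)^s(r/\rho)^{m-1}
 \lesssim(r/\delta)^s.
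\]
Call $\phi$ good for $(U,e)$ if the following two conditions hold. First, for each
dyadic $r\geq\delta$, this number of fibres is at most $\log^2(1/\delta)$ times
the above bound. Second, the set $G=\{\mathbf z:e\in\Sigma(U,\mathbf z)\}$
satisfies $\phi^{\otimes(\ell+1)}(G)\geq\|\phi\|^{\ell+1}/2$. By Markov's
inequality and \eqref{typical}, each $\phi$ is good with probability at least
$1/2$.

Call $(U,e)$ good if $U+\R e\in\cE$ and the good fibres carry at least a quarter
of $\sum\|\phi\|$. Then
\begin{equation}\label{goodpairs}
 \mu_{n,m}(\cE)\lesssim\Prob\bigl((U,e)\text{ is good}\bigr).
\end{equation}
Let $\cE'$ consist of the planes $U$ which occur in a good pair. The good fibres
show that $P_U$ $(s,v)$-collapses $\mu$ for each $U\in\cE'$.

\emph{Step 4: counting.} Fix $U\in\cE'$. Cover $U$ by boundedly overlapping balls
of radius $2K\delta$, in such a way that each set of diameter at most $K\delta$
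lies in one of them. Let $R$ range over those of their preimages under $P_U$ which
have positive $\mu$-measure, and put
\[
 \Lambda=\sum_R\mu(R)^{-\ell}(\mu|_R)^{\otimes(\ell+1)}.
\]
This measure does not depend on $e$, and $\|\Lambda\|\lesssim1$. Let $(U,e)$ be
good. Each good fibre $\phi$ is carried by one of these sets, say $R_\phi$, and
each $R$ is used by $\lessapprox1$ good fibres. Thus
$\sum_\phi\mu(R_\phi)\lessapprox1$, where we sum over the good fibres. By (1) and
H\"older's inequality,
\[
 \Lambda(G)\geq\frac12\sum_\phi\frac{\|\phi\|^{\ell+1}}{\mu(R_\phi)^\ell}
 \geq\frac{\bigl(\sum_\phi\|\phi\|\bigr)^{\ell+1}}
 {2\bigl(\sum_\phi\mu(R_\phi)\bigr)^\ell}\gtrapprox1.
\]
By Fubini's theorem, \eqref{sphere} and \eqref{volume},
\[
 \Prob\bigl((U,e)\text{ is good}\bigm|U\bigr)
 \lessapprox\int\vol\Sigma(U,\mathbf z)\,d\Lambda(\mathbf z)\lessapprox\delta^\ell.
\]
Together with \eqref{goodpairs}, this proves the proposition.
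\end{proof}

\section{Applications}\label{appl}

We treat the two parts of Theorem \ref{exceptional} together. Let $D$ be the
dimension of $\Gh$ or of $G(d,m)$, and let $N$ be $N(p,q)$ or $pq$, accordingly.

\begin{proof}[Proof of the upper bounds in Theorem \ref{exceptional}]
We only use that $E$ is analytic and $\dim E\geq a$. By countable stability, it is
enough to bound the dimension of $\cE=\{V:\dim P_V(E)<s_0\}$ for each $s_0<s$ so
close to $s$ that $s_0>m-p$ and $a-s_0<q$. Choose $v>a-s$ and $\gamma>0$ with
$s_0+v+2\gamma<a$. The decomposition \eqref{parts} of $(s_0,v)$ has the given $p$
and $q$, and $(\sigma-\beta)_+\leq\chi$. By Frostman's lemma, after a translation,
there is a probability measure $\mu$ with compact support in $E\cap[0,1)^d$ such
that $\mu(B(z,r))\lesssim r^{s_0+v+2\gamma}$.

Let $V\in\cE$. The set $P_V(\spt\mu)$ has finite covers by dyadic cubes of $V$ for
which the sum of the $s_0$th powers of the side lengths is arbitrarily small. Given
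such a cover, minimize this sum among all dyadic covers by cubes no smaller than
its smallest cube (compare \cite[Lemma 2]{GGM}). In a minimizing cover, at most
$(r/\delta)^{s_0}$ cubes of side $\delta$ lie in any dyadic cube of side $r$. By
pigeonholing, there are thus arbitrarily large $j$ for which we have a family of
cubes of side $\delta=2^{-j}$ with this property, whose preimages $R$ under $P_V$
have total $\mu$-measure at least $j^{-2}$.

We cut each $\mu|_R$ into pieces by the usual two-ends procedure. As long as the
remaining part $\phi$ has mass at least $\delta^{s_0+\gamma}$, choose a dyadic cube
$Q\subset[0,1)^d$ of side $\rho\geq\delta$ which maximizes $\phi(Q)/\rho^v$, and
remove the piece $\phi|_Q$. By maximality,
\begin{equation}\label{twoends}
 \phi(Q\cap B(z,r))\lesssim(r/\rho)^v\phi(Q)\quad\text{for } r\geq\delta,
\end{equation}
and $\rho^v\delta^{s_0+\gamma}\leq\phi(Q)\lesssim\rho^{s_0+v+2\gamma}$. The latter
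gives
\begin{equation}\label{gap}
 \Delta=\delta/\rho\lesssim\delta^{\gamma/(s_0+2\gamma)}.
\end{equation}
Each pair $(R,Q)$ yields at most one piece, and the total mass left over is
$\lesssim\delta^\gamma$. So for some $\rho$, the pieces of side $\rho$ have total
mass at least $2j^{-4}$.

For a dyadic cube $Q$ of side $\rho$, let $\mu^Q$ be $\mu|_Q/\mu(Q)$ rescaled to
the unit cube. The cubes $Q$ whose pieces have total mass at least $j^{-4}\mu(Q)$
have total $\mu$-measure at least $j^{-4}$. For each of them, the rescaled pieces
and \eqref{twoends} show that $P_V$ $(s_0,v)$-collapses $\mu^Q$ at scale $\Delta$
with a constant $\lesssim j^4$.

Let $\cE_{j,\rho}$ be the set of $V$ for which this happens with given $j$ and
$\rho$, and fix $\eps>0$. By \eqref{gap}, Theorem \ref{main} applies to each
$\mu^Q$ when $j$ is large. Using stability and averaging over $Q$ with the weights
$\mu(Q)$, we find that a $\Delta$-separated subset of $\cE_{j,\rho}$ has
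$\lesssim j^4\Delta^{-(D-N+\chi)-\eps}$ elements. Every $V\in\cE$ belongs to sets
$\cE_{j,\rho}$ with arbitrarily large $j$, and
$\sum_{j,\rho}j^4\Delta^\eps<\infty$ by \eqref{gap}. Hence
$\dim\cE\leq D-N+\chi+2\eps$.
\end{proof}

The lower bound in part (2) is known \cite[Theorem 1.4]{CCLLMS}. As there, we embed
the planar example of Kaufman and Mattila \cite{KM}. In the isotropic case the
choice of the coordinates matters.

\begin{proof}[Proof of sharpness in Theorems \ref{exceptional} and \ref{main}]
Take $s_0<s$ close to $s$, and write $s_0=m-p+\sigma$ and $a-s_0=q-1+\beta$, with
$0<\sigma,\beta<1$. Put $\tau=(\sigma-\beta)_+$, so that $\tau\to\chi$ as
$s_0\to s$. Let $\delta_k\to0$ sufficiently fast. If $0<\alpha<1$ and the integers
$b_k$ are comparable to $\delta_k^{-\alpha}$, the set
\[
 X(b_k)=\{t\in[0,1]:\dist(t,b_k^{-1}\Z)\leq\delta_k\text{ for all }k\}
\]
has dimension $\alpha$; see \cite[Examples 4.6 and 4.7]{F}. Put
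$b_k=\lceil\delta_k^{-\beta}\rceil$. If $\tau>0$, let
$b'_k=\lceil\delta_k^{-\tau}\rceil$, $b''_k=b_kb'_k$ and $\Theta=X(b'_k)$. If
$\tau=0$, let $b''_k=\lceil\delta_k^{-\sigma}\rceil$ and $\Theta=\{0\}$. The set
$F=X(b_k)\times X(b''_k)$ has dimension $\beta+\sigma$, by the product inequality
and the obvious covers at the scales $\delta_k$. For $\theta\in\Theta$, the set
$f_\theta(F)$ lies within $O(\delta_k)$ of $(b''_k)^{-1}\Z$, so
$\dim f_\theta(F)\leq\sigma$.

Let $\mathcal J$ be a set of $q$ column indices, with a distinguished element
$j^*$. In the isotropic case, list the columns of $A_2$, then those of $A_1$, then
those of $A_3$. Let $\mathcal J$ consist of the first $q$ in this list, and let
$j^*$ be the $q$th. The compact set
\[
 E=\{(y,x)\in[0,1]^d:y_i=0\text{ for }i<p,\ x_j=0\text{ for }j\notin\mathcal J,\
 (x_{j^*},y_p)\in F\}
\]
has dimension $(m-p)+(q-1)+\beta+\sigma=a$. Suppose that
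\begin{equation}\label{example}
 \theta=-M_{pj^*}\in\Theta,\qquad M_{ij}=0\text{ for all other }
 (i,j)\in\{1,\dots,p\}\times\mathcal J.
\end{equation}
Then $\pi_M(E)\subset\{0\}^{p-1}\times f_\theta(F)\times\R^{m-p}$, and so
$\dim P_{V_M}(E)\leq s_0<s$.

We claim that \eqref{example} sets $N-1$ of the $D$ free coordinates equal to zero
and confines one more to $-\Theta$. This is clear for $G(d,m)$, and for $\Gh$ when
$q\leq n-m$. If $q>n-m$, the first $p$ rows of $A_2$ vanish, so the first $p$ rows
of $A_1$ are those of the symmetric matrix $S$ in \eqref{isotropic}. Exactly
$\binom h2$ of the conditions on $S$ are then repeated. The condition at $(p,j^*)$
is not among them, since the last corner of a leading rectangular block either is
diagonal or has its mirror image outside the block. This proves the claim. The
planes \eqref{example} therefore form a set of dimension $D-N+\tau$, and letting
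$s_0\to s$ finishes the proof of Theorem \ref{exceptional}.

For Theorem \ref{main}, take $\sigma$ and $\beta$ from \eqref{parts} and repeat the
construction at the single scale $\delta$, with the finite set
$b^{-1}\Z\cap[0,1]$ in place of each $X(b)$. Let $\mu$ be the uniform product
measure on $E$, and let $M$ be a bounded matrix satisfying \eqref{example}. A ball
of radius $r\geq\delta$ meets $\lesssim(r/\delta)^s$ of the $\delta$-cubes which
meet $\pi_M(E)$. Their preimages $R$ satisfy
$\mu(R\cap B(z,r))\lesssim\delta^sr^v$, as one sees by integrating first in $y$.
The measures $\mu|_R$ with $\mu(R)\gtrsim\delta^s$ are thus fibres, with a bounded
constant. The $\delta$-neighbourhood of these planes $V_M$ has measure
$\gtrsim\delta^{N-\tau}$, so by stability the exponent cannot be increased.
\end{proof}

When $s=a\leq m$, Theorem \ref{exceptional}(1) reduces to
\cite[Theorem 4.3(1)]{H}, and shows that this estimate is sharp. When $m=1$, every
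line is isotropic and the result is that of \cite{CCLLMS}. For the full
Grassmannian, Gan \cite{G1} obtained the sharp value in certain ranges by means of
the Brascamp--Lieb inequality. In \cite{G2} he showed that over prime fields the
formula in part (2) follows from the planar Furstenberg estimate, so the principle
that the planar case determines the others is due to him. The recent theorems of
Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} are of a different kind. They assume
that the planes do not concentrate locally near Schubert cycles, whereas no
assumption on the planes is made here.

Finally, we obtain the sharp form of \cite[Corollary 4.5(1)]{H}, for every
threshold.

\begin{corollary}\label{heisenberg}
Let $0<m\leq n$, and let $a,s,p,q,\chi$ be as in Theorem \ref{exceptional} with
$d=2n$. Taking the supremum over all Borel sets $E\subset\He^n$ with
$\dimH E=a+2$, we have
\[
 \sup_E\dim\{V\in\Gh:\dim P_\Hor(E)<s\}=2nm-\frac{m(3m-1)}2-N(p,q)+\chi.
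\]
\end{corollary}

\begin{proof}
The set $\Pi(E)$ is analytic and has dimension at least $a$ by \eqref{drop}, and
$P_\Hor(E)=P_V(\Pi(E))\times\{0\}$. This gives the upper bound. For the lower
bound, it suffices to note that $\dimH(E_0\times[0,1])=\dim E_0+2$ for compact
$E_0\subset\R^{2n}$. One inequality is \eqref{drop}. For the other, apply the mass
distribution principle to the product of a Frostman measure on $E_0$ and Lebesgue
measure, using that a Heisenberg ball of radius $r$ lies over a Euclidean ball of
radius $r$ and meets each vertical line in length at most $2r^2$.
\end{proof}

\end{document}
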